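\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\newtheorem{exe}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\la}{\lambda}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\bB}{{\mathbf B}_+}
\newcommand{\Supp}{{\rm Supp}\,}

\begin{document}
\title{Galois conjugates of dynamical degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a surjective endomorphism of a projective variety of dimension $d$,
in any characteristic, or an automorphism of a compact K\"ahler manifold of
dimension $d$. We prove that the Galois conjugates of each dynamical degree of
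$f$ lie on a number of circles centered at the origin which is bounded in terms
of $d$ alone. For automorphisms this was known when $d\leq 3$. In the K\"ahler
case the bound holds for every eigenvalue of $f^*$ on the cohomology.

In the projective case, we show that the absolute values of the conjugates of
$\la_1(f)$ generate a group of rank at most $d$. If $\la_1(f)^2>\la_2(f)$, there
are at most $d(d+1)/2$ such absolute values. Both bounds are optimal.

The proofs start from Xie's computation of the spectrum of the big cone. We use
it to construct a class which involves at most $d$ eigenvalues of $f^*$ and is
ample away from finitely many preperiodic subvarieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bk$ be an algebraically closed field, let $X$ be a projective variety over
$\bk$ of dimension $d\geq 1$, and let $f:X\to X$ be a surjective endomorphism.
Varieties and subvarieties are always irreducible and reduced. The eigenvalues
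of $f^*$ on $N^1(X)_\C$ are non-zero algebraic integers, and their degrees over
$\Q$ are unbounded already for $d=2$. This paper shows that the dimension
nevertheless restricts the position of their Galois conjugates.

For a non-zero algebraic number $\beta$, let $c(\beta)$ be the number of distinct
absolute values of its complex conjugates. Thus the conjugates of $\beta$ lie on
exactly $c(\beta)$ circles centered at $0$. We have
\begin{equation}\label{equc}
c(\beta_1\beta_2)\leq c(\beta_1)c(\beta_2)
\quad\text{and}\quad c(\beta^r)=c(\beta)\ \text{ for } r\in\Z\setminus\{0\}.
\end{equation}

\subsection{Cohomological Lyapunov exponents}
Let $N^i(X)_\R$ be the dual of the space of $i$-cycles modulo numerical
equivalence. The \emph{dynamical degree} $\la_i=\la_i(f)$ is the spectral radius
of $f^*$ on $N^i(X)_\R$. For $L$ ample it equals
$\lim_n((f^n)^*L^i\cdot L^{d-i})^{1/n}$. The ratios $\mu_i:=\la_i/\la_{i-1}$ are
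the \emph{cohomological Lyapunov exponents}. They satisfy
$\mu_1\geq\dots\geq\mu_d>0$, see \cite{Dang}. For an automorphism of a compact
K\"ahler manifold one uses $H^{i,i}(X,\R)$ and a K\"ahler class instead.

A subvariety $V$ is \emph{periodic} if $f^r(V)=V$ for some $r\geq 1$. We then set
$\mu_i(V):=\mu_i(f^r|_V)^{1/r}$ and $\delta(V):=\prod_{i=1}^{\dim V}\mu_i(V)$.

Xie attaches a spectrum to an invariant open salient cone, and proves that the
corresponding generalized eigenspaces together meet the cone. His computation of
this spectrum for the big cone gives the following result.

\begin{thm}[{\cite[Theorems 1.3 and 1.4]{Xie25}}]\label{thmxie}
Each $\mu_i$ is an eigenvalue of $f^*$ on $N^1(X)_\R$. The sum of the generalized
eigenspaces for $\mu_1,\dots,\mu_d$ contains a big class.
\end{thm}

\subsection{Circles of conjugates}
If $f$ is a polarized endomorphism of a complex projective manifold, then all
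eigenvalues on a given cohomology group have the same absolute value, by Serre
\cite{Serre}. If $f$ is an automorphism of a surface, then $\la_1$ is $1$, a
quadratic unit or a Salem number \cite{Cantat01,McMullen}, so $c(\la_1)\leq 3$.
For automorphisms of compact K\"ahler threefolds, Lo Bianco \cite{LoBianco} proved
that $c(\la_1)\leq 6$. The problem of finding such constraints in higher dimension
is raised in Cantat's list of open problems \cite{Cantat18}. We state it as follows.

\begin{que}\label{que}
Is $c(\la_k(f))$ bounded by a constant depending only on $d$?
\end{que}

Lo Bianco's theorem is the closest earlier result. We know of no bound for
$d\geq 4$ outside special classes such as tori and hyperk\"ahler manifolds. The
recent work of Hu and Jiang \cite{HuJiang} gives constraints of another kind: it
bounds the Jordan blocks at the spectral radii. The regularity of $f$ is
essential, since a rational map can have a transcendental dynamical degree
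\cite{BDJ}.

\subsection{Main results}
We answer Question \ref{que} affirmatively. The first result concerns all
eigenvalues on divisors.

\begin{thm}\label{thmdivintro}
Let $\beta$ be an eigenvalue of $f^*$ on $N^1(X)_\C$. There is a periodic
subvariety $V$, of dimension $e\geq 1$, such that every conjugate $\beta'$ of
$\beta$ satisfies
$$|\beta'|\,\mu_{i_1}(V)\cdots\mu_{i_{e-1}}(V)=\delta(V)
\quad\text{or}\quad
|\beta'|^2\mu_{i_1}(V)\cdots\mu_{i_{e-2}}(V)=\delta(V)$$
for some indices $i_j$, not necessarily distinct. The second case occurs only if
$e\geq 2$.

In particular, $c(\beta)\leq 4^{d-1}$. The numbers $|\beta'|$ generate a subgroup
of $\R_{>0}$ of rank at most $d$, and at most $d-1$ if $f$ is an automorphism.
\end{thm}

\begin{cor}\label{corintro}
We have $c(\la_k)\leq 4^{k(d-1)}$ for $k=1,\dots,d$. If $\la_1$ is a Pisot number,
then its degree is at most $2d+1$.
\end{cor}

For automorphisms of K\"ahler manifolds we can treat the whole cohomology, and
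hence all dynamical degrees as well.

\begin{thm}\label{thmkahintro}
Let $f$ be an automorphism of a compact connected K\"ahler manifold $X$ of
dimension $d$. Every eigenvalue $\beta$ of $f^*$ on $H^*(X,\C)$ satisfies
$c(\beta)\leq 4^{d^3}$. If $\beta$ is an eigenvalue on $H^2(X,\C)$, then
$c(\beta)\leq 4^{d-1}$.
\end{thm}

When $\mu_1>\mu_2$, we find the exact bound for $\la_1$.

\begin{thm}\label{thmoptintro}
Let $f$ be a surjective endomorphism of a projective variety of dimension
$d\geq 2$, with $\la_1^2>\la_2$. Every real conjugate of $\la_1$ is one of
$\mu_1,\dots,\mu_d$. Every non-real conjugate has absolute value
$\sqrt{\mu_i\mu_j}$ for some $i<j$. In particular, $c(\la_1)\leq d(d+1)/2$.
\end{thm}

For $d=2,3$ this bound is the number $3$, resp.\ $6$, recalled above. Example
\ref{exeopt} shows that it is optimal for every $d$, and so are the rank bounds in
Theorem \ref{thmdivintro}. We do not expect the other constants to be optimal. In
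particular, we do not know whether $c(\la_1)\leq d(d+1)/2$ holds when
$\la_1^2=\la_2$.

\subsubsection{Strategy}
Serre's argument applies the Hodge--Riemann relations to an ample eigenclass,
which does not exist in general. Theorem \ref{thmxie} provides a substitute that
involves at most $d$ eigenvalues, but it is only big. Xie also computes the
spectrum of the ample cone \cite[Theorem 1.5]{Xie25}. It collects the exponents
of all periodic subvarieties, so it gives no bound in terms of $d$.

In Theorem \ref{thmamp} we average Xie's big class along its orbit. The result
involves the same eigenvalues, and its augmented base locus lies in finitely many
preperiodic subvarieties. The underlying idea also comes from \cite{Xie25}: an
orbit rarely meets a non-periodic subvariety, so big classes behave like ample
ones along it. We then restrict an eigenclass to a minimal periodic subvariety on
which it is non-zero. This choice is the same for all its Galois conjugates, and
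none of them sees the base locus. Serre's argument then applies.

\section{Big classes and eigenspaces}\label{secprelim}

In this section and the next one we work in either of two settings.
\begin{itemize}
\item[(P)] $X$ is a normal projective variety over $\bk$, $f$ is a surjective
endomorphism, and $N:=N^1(X)_\R$.
\item[(K)] $X$ is a compact connected K\"ahler manifold, $f$ is an automorphism,
and $N:=H^{1,1}(X,\R)$. Here ``ample'' means K\"ahler, and subvarieties and closed
subsets are analytic.
\end{itemize}
In both settings $f$ is finite, and $f^*$ is an automorphism of $N$ which maps the
ample cone onto itself. For $D\in N$ and $n\in\Z$, set $D_n:=(f^*)^nD$. We write
$D\leq D'$ if $D'-D$ is nef. Let $E\subseteq N$ be the sum of the generalized
eigenspaces of $f^*$ for $\mu_1,\dots,\mu_d$.

A non-zero product of generalized eigenvectors of $f^*$ is a generalized
eigenvector for the product of the eigenvalues. In top degree, $f^*$ is
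multiplication by $\la_d$. We use these two facts without further mention.

\subsection{Standard facts}
For a big class $D$, let $\bB(D)\subsetneq X$ be its augmented base locus
\cite{ELMNP,Birkar} in setting (P), and its non-K\"ahler locus \cite{Boucksom} in
setting (K).

\smallskip
\noindent{\bf (B1)} The set $\bB(D)$ is closed. It is empty if $D$ is ample, and it
does not change when $D$ is multiplied by a positive number. Moreover
$\bB(D+D')\subseteq\bB(D)\cup\bB(D')$ and $\bB(f^*D)\subseteq f^{-1}(\bB(D))$.

\smallskip
\noindent{\bf (B2)} There is a modification $\pi:X'\to X$ with $\pi^*D=H+F$, where
$H$ is ample and $F$ is an effective $\R$-Cartier divisor with
$\pi(\Supp F)\subseteq\bB(D)$. In setting (K), we may take $X'$ and the components
of $F$ to be smooth.

\smallskip
In setting (P), to get (B2), choose $H_0$ ample such that $D-H_0$ is the class of a
$\Q$-divisor with stable base locus $\bB(D)$. Blow up the base ideal of a suitable
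multiple. This gives $\pi^*(D-H_0)=P+F_0$, with $P$ nef and $-F_0$ relatively
ample. Take $F=(1+\eta)F_0$ for a small $\eta>0$. In setting (K), take a K\"ahler
current in $D$ with analytic singularities along $\bB(D)$
\cite[Theorem 3.17]{Boucksom}, resolve them, and subtract a small exceptional
divisor.

\smallskip
\noindent{\bf (S)} If $A,B$ are ample and $(A^d)>d\,(A^{d-1}\cdot B)$, then $A-B$ is
big. This is Siu's inequality \cite[Theorem 2.2.15]{Laz} for projective varieties,
and Popovici's theorem \cite{Popovici} in setting (K).

\smallskip
\noindent{\bf (H)} Let $Y$ be a projective variety of dimension $e\geq 2$, and let
$A_1,\dots,A_{e-2}$ be ample real classes. Then the form
$(a\cdot b\cdot A_1\cdots A_{e-2})$ on $N^1(Y)_\R$ is non-degenerate and has exactly
one positive eigenvalue.

\smallskip
This is the Hodge index theorem. For real classes, the bound on positive
eigenvalues follows from the rational case by continuity. For non-degeneracy,
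suppose that $a$ lies in the kernel, and write $A_1=B+B'$ with $B,B'$ ample.
Replace $A_1$ by $B$, resp.\ $B'$, to get two forms. For both, $a$ is orthogonal to
$A_1$. The two squares of $a$ are therefore $\leq 0$, and their sum is $0$. So $a$
lies in the kernel of both forms. In this way we replace the $A_i$, one at a time,
by small multiples of one rational ample class, and we conclude that $a=0$.

\subsection{The spectrum of the big cone}
\begin{pro}\label{probig}
The space $E$ contains a big class.
\end{pro}

\begin{proof}
In setting (P) this is Theorem \ref{thmxie}. We adapt Xie's argument to setting (K).

Suppose that $E$ does not meet the big cone. Consider the linear forms on $N$ which
vanish on $E$ and are non-negative on big classes. By the Hahn--Banach theorem they
form a non-zero cone. This cone is closed, salient and invariant under the
transpose of $f^*$. By the Perron--Frobenius theorem it contains some $\gamma\neq 0$
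with $\gamma\circ f^*=\nu\gamma$ and $\nu>0$. As $\gamma|_E=0$, we have $\nu\neq\mu_j$
for all $j$.

Set $\phi_a:=\la_a\nu^{-a}$. The ratios $\phi_a/\phi_{a-1}=\mu_a/\nu$ are
non-increasing and different from $1$. So $\phi_a$ attains its maximum at a unique
index $i$. Let $L$ be ample, and set $M:=\nu^{-m}L_{2m}+\nu^mL$. As $m\to\infty$,
$$(M^d)\geq\nu^{m(d-2i)}(L_{2m}^i\cdot L^{d-i})=\nu^{md}\phi_i^{2m}e^{o(m)}.$$
Since $L_{2m}^a\cdot L_m=(f^m)^*\big((f^m)^*L^a\cdot L\big)$, this class has norm at
most $(\la_a\la_{a+1})^me^{o(m)}$. Hence
$$(M^{d-1}\cdot L_m)\leq\nu^{md}\max_{0\leq a<d}(\phi_a\phi_{a+1})^me^{o(m)}.$$
We have $\phi_a\phi_{a+1}<\phi_i^2$ for every $a$. So by (S), the class $M-3L_m$ is big
for large $m$. But $\gamma(M-3L_m)=-\nu^m\gamma(L)<0$, which is a contradiction.
\end{proof}

\section{Ampleness away from periodic subvarieties}

We keep the notation of Section \ref{secprelim}.

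\begin{thm}\label{thmamp}
There is a big class $A\in E$ such that $\bB(A)$ is contained in a finite union of
sets $f^{-n}(W)$, where $n\geq 0$ and $W\subsetneq X$ is a periodic subvariety.
\end{thm}

We need two lemmas, which are proved at the end of the section. The first is a
uniform version of the weak dynamical Mordell--Lang theorem. Its proof is the usual
Noetherian argument, c.f.\ \cite{BGT}.

\begin{lem}\label{lemvisit}
Let $Y\subsetneq X$ be closed and let $\epsilon>0$. There are a constant $C\geq 0$
and a finite union $Z$ of periodic subvarieties contained in $Y$ with the following
property. Let $x\in X$, and let $J\subseteq\Z_{\geq 0}$ be a finite interval such that
$f^n(x)\notin Z$ for all $n\in J$. Then
$$\#\{n\in J\mid f^n(x)\in Y\}\leq\epsilon\,\#J+C.$$
\end{lem}

The second lemma says that no single term dominates a Gaussian average of an orbit
of ample classes.

\begin{lem}\label{lemspread}
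Set $\rho:=\dim N$. Let $r\geq 1$ be an integer, and set
$w_n:=\exp(-n^2/(\rho r)^2)$. For every ample class $L$ and every $n\in\Z$,
$$w_nL_n\leq\frac{3\rho}{r}\sum_{|j|\leq\rho r}w_{n+j}L_{n+j}.$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{thmamp}]
By Proposition \ref{probig} there is a big class $D\in E$. Write $D=L+G$ with $L$
ample and $G$ big. Set $Y:=\bB(G)$, and choose $K\geq 1$ such that $G+KL$ is ample.

Apply Lemma \ref{lemvisit} to $Y$ and $\epsilon:=(54K\rho^2)^{-1}$ to get $Z$ and $C$.
Fix an integer $r\geq\max\{1,18K\rho C\}$, and let $w_n$ be as in Lemma
\ref{lemspread}. The norm of $(f^*)^n$ grows at most exponentially in $|n|$. So the
series
$$\Lambda:=\sum_{n\in\Z}w_nL_n$$
converges, and its sum is ample. Choose an integer $T\geq 0$ such that
\begin{equation}\label{equtail}
\sum_{|n|>T}w_nL_n\leq\frac{1}{3K}\Lambda.
\end{equation}
Define
$$A:=\sum_{n\in\Z}w_nD_{n+T}\in E.$$

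Let $x\in X$ be a point outside $\bigcup_{n=0}^{2T}f^{-n}(Z)$. We show that $A$ is big
and $x\notin\bB(A)$, which proves the theorem. Set
$$I_0:=\{n\mid |n|\leq T,\ f^{n+T}(x)\in Y\},\qquad I:=I_0\cup\{n\mid |n|>T\}.$$
By Lemma \ref{lemvisit}, any $2\rho r+1$ consecutive integers include at most
$3\epsilon\rho r+C$ elements of $I_0$. Summing Lemma \ref{lemspread} over $n\in I_0$,
we get
$$\sum_{n\in I_0}w_nL_n\leq\frac{3\rho}{r}(3\epsilon\rho r+C)\Lambda
\leq\frac{1}{3K}\Lambda.$$
Together with \eqref{equtail}, this shows that
$\Lambda':=\Lambda-K\sum_{n\in I}w_nL_n\geq\Lambda/3$ is ample. Now
$$A=\sum_{n\notin I}w_nG_{n+T}+\Big(\sum_{n\in I}w_n(G+KL)_{n+T}+(f^*)^T\Lambda'\Big).$$
The class in parentheses is ample. The first sum is finite. For each of its terms we
have $n+T\geq 0$ and $x\notin f^{-(n+T)}(Y)\supseteq\bB(G_{n+T})$. We conclude by (B1).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemvisit}]
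We use Noetherian induction on $Y$. The empty set is trivial. If $Y$ has $s\geq 2$
irreducible components, apply the induction hypothesis to each of them with
$\epsilon/s$. If $Y$ is irreducible and periodic, take $Z=Y$.

Now let $Y$ be irreducible and not periodic. As $f$ is finite, we have
$f^j(Y)\not\subseteq Y$ for every $j\geq 1$. Choose an integer $q\geq 2/\epsilon$. Then
$$Y':=Y\cap\bigcup_{j=1}^qf^{-j}(Y)$$
is a proper closed subset of $Y$. Two visits of an orbit to $Y\setminus Y'$ are more
than $q$ steps apart. So there are at most $\epsilon\,\#J/2+1$ such visits during $J$.
The visits to $Y'$ are bounded by the induction hypothesis for $Y'$ and $\epsilon/2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemspread}]
Fix $n$. Set $\nu:=\exp(-2n/(\rho r)^2)$ and $u:=\nu f^*$. For $|j|\leq\rho r$ we have
\begin{equation}\label{equweight}
w_{n+j}=w_n\nu^je^{-j^2/(\rho r)^2}\geq w_n\nu^j/3.
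\end{equation}
Let $1\leq t\leq r$. Let $a_0,\dots,a_\rho\in\R$ be the coefficients of the
characteristic polynomial of $u^t$, and let $a_l$ be one of largest absolute value. By
the Cayley--Hamilton theorem,
$$L_n=-\sum_{i\neq l}\frac{a_i}{a_l}\,u^{t(i-l)}L_n\leq\sum_{0<|i|\leq\rho}u^{ti}L_n,$$
because all the classes $u^jL_n$ are ample. Sum this over $t$. An integer $j$ can be
written as $ti$, with $1\leq t\leq r$ and $0<|i|\leq\rho$, in at most $\rho$ ways. So
$$rL_n\leq\rho\sum_{|j|\leq\rho r}\nu^jL_{n+j}.$$
We conclude by \eqref{equweight}.
\end{proof}

\section{The action on divisors}

In this section $f$ is a surjective endomorphism of a projective variety $X$ over $\bk$.

\begin{proof}[Proof of Theorem \ref{thmdivintro}]
Choose an eigenvector $\alpha\in N^1(X)\otimes\Q(\beta)$ for $\beta$. Among the periodic
subvarieties on which $\alpha$ is not numerically trivial, let $V$ be minimal for
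inclusion. Such subvarieties exist, since $X$ is one. Set $e:=\dim V\geq 1$.

Let $\beta'=\sigma(\beta)$ for an embedding $\sigma:\Q(\beta)\to\C$. Then
$\alpha':=\sigma(\alpha)$ is an eigenvector for $\beta'$. For every curve $\Gamma$ we have
$(\alpha'\cdot\Gamma)=\sigma(\alpha\cdot\Gamma)$. So $\alpha'$ is not numerically trivial on
$V$, and it is numerically trivial on every periodic subvariety properly contained in $V$.

Let $r$ be a period of $V$. Replace $X$ by the normalization of $V$, $f$ by the lift of
$f^r$, $\alpha'$ by its pullback, and $\beta'$ by $\beta'^r$. The relations to be proved are
replaced by their $r$-th powers. We are now in setting (P), with $\dim X=e$ and
$\delta(V)=\la_e$. The class $\alpha'$ is non-zero, and it is numerically trivial on every
periodic subvariety $W\subsetneq X$. It is also numerically trivial on $f^{-n}(W)$, because
$$\beta'^n(\alpha'\cdot\Gamma)=(\alpha'\cdot f^n_*\Gamma)=0$$
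for every curve $\Gamma\subseteq f^{-n}(W)$.

If $e=1$, then $\beta'=\la_1$ and we are done. Assume that $e\geq 2$. Let $A\in E$ be as in
Theorem \ref{thmamp}, and write $\pi^*A=H+F$ as in (B2). The non-zero class
$a:=\pi^*\alpha'$ is numerically trivial on every component of $F$. So every intersection
number involving both $a$ and $F$ vanishes. It follows that
$$(\alpha'\cdot A^{e-1})=(a\cdot H^{e-1})\quad\text{and}\quad
(\alpha'\cdot\overline{\alpha'}\cdot A^{e-2})=(a\cdot\overline a\cdot H^{e-2}).$$
If the first number is zero, then the second is negative, by (H) applied to the real and
imaginary parts of $a$. So at least one of them is non-zero. Decompose $A$ into generalized
eigenvectors for $\mu_1,\dots,\mu_e$ and expand. We get
$$\beta'\mu_{i_1}\cdots\mu_{i_{e-1}}=\la_e\quad\text{or}\quad
|\beta'|^2\mu_{i_1}\cdots\mu_{i_{e-2}}=\la_e.$$
This proves the first statement.

For $e\geq 2$, counting multisets of indices gives
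\begin{equation}\label{equcount}
c(\beta)\leq\binom{2e-2}{e-1}+\binom{2e-3}{e-2}=3\binom{2e-3}{e-2}\leq 4^{e-1}.
\end{equation}
Finally, all the numbers $|\beta'|$ lie in the group generated by the $\sqrt{\mu_i(V)}$. This
group has rank at most $e$. If $f$ is an automorphism, then $\delta(V)=1$ and the rank is at
most $e-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corintro}]
We have $\la_k=\mu_1\cdots\mu_k$, and each $\mu_i$ is an eigenvalue on $N^1(X)_\R$ by Theorem
\ref{thmxie}. So the first statement follows from Theorem \ref{thmdivintro} and \eqref{equc}.

Let $\la_1$ be a Pisot number with $s\geq 1$ real conjugates and $t$ pairs of non-real ones. By
Mignotte's theorem \cite{Mignotte}, in any multiplicative relation among its conjugates all
exponents are equal. So their absolute values generate a group of rank at least $s+t-1$. Hence
$s+t\leq d+1$, and $s+2t\leq 2d+1$.
\end{proof}

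\section{The action on cohomology}

In this section we work in setting (K). Let $W\subsetneq X$ be a subvariety of period $r$.
Functorial resolution of singularities \cite{Wlo} gives a compact K\"ahler manifold
$\widetilde W\to W$, to which $f^r|_W$ lifts as an automorphism.

We call an eigenvalue $\beta$ of $f^*$ on $H^k(X,\C)$ \emph{induced} if, for some such $W$ and
$r$, the number $\beta^r$ is an eigenvalue of the lift on $H^k(\widetilde W,\C)$. All these
operators are defined over $\Q$. So the conjugates of $\beta$ are eigenvalues on $H^k(X,\C)$,
and either all of them are induced or none is.

\begin{lem}\label{lemalt}
Let $1\leq k\leq d$, and let $\beta$ be an eigenvalue on $H^k(X,\C)$ which is not induced. Then
one of the following holds:
\begin{itemize}
\item[(i)] $|\beta|^2\nu_1\cdots\nu_{d-k}=1$;
\item[(ii)] $k\geq 2$ and $\beta\gamma\,\nu_1\cdots\nu_{d-k+1}=1$ for an eigenvalue $\gamma$ on
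$H^{k-2}(X,\C)$.
\end{itemize}
Here the $\nu_j$ belong to $\{\mu_1,\dots,\mu_d\}$ and are eigenvalues on $H^2(X,\C)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thmkahintro}]
We first treat $H^2$, by induction on $d$. The case $d=1$ is trivial. If $\beta$ is induced, we
use the induction hypothesis and \eqref{equc}. Otherwise Lemma \ref{lemalt} applies to every
conjugate of $\beta$, with $\gamma=1$ in case (ii). The count \eqref{equcount} then gives
$c(\beta)\leq 4^{d-1}$.

By Poincar\'e duality, the eigenvalues on $H^{2d-k}$ are the inverses of those on $H^k$. So it is
enough to show that $c(\beta)\leq 4^{kd^2}$ for every eigenvalue $\beta$ on $H^k$ with
$0\leq k\leq d$. We use induction on $d$ and then on $k$. The case $k=0$ is trivial.

Suppose that $\beta$ is induced from $W$, and set $e:=\dim W<d$. Then $\beta^r$ or $\beta^{-r}$
is an eigenvalue on the cohomology of $\widetilde W$ in degree $\min\{k,2e-k\}$. So the induction
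hypothesis gives the bound.

Suppose that $\beta$ is not induced. If all its conjugates satisfy (i), then
$$c(\beta)\leq\binom{2d-k-1}{d-k}\leq 4^{d-1}.$$
Otherwise one conjugate satisfies (ii). By \eqref{equc}, the induction hypothesis and the case
of $H^2$,
$$c(\beta)\leq c(\gamma)\prod_jc(\nu_j)\leq 4^{(k-2)d^2}\,4^{(d-1)(d-k+1)}\leq 4^{kd^2}.$$
This completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemalt}]
As $f^*$ preserves the Hodge decomposition, there is an eigenvector $\alpha$ for $\beta$ of pure
Hodge type. Since $\beta$ is not induced, $\alpha$ pulls back to zero on $\widetilde W$ for every
periodic $W\subsetneq X$.

Let $A\in E$ be as in Theorem \ref{thmamp}, and write $\pi^*A=H+F$ as in (B2). Set
$a:=\pi^*\alpha\neq 0$. We claim that $a|_{F'}=0$ for every component $F'$ of $F$. As $f$ is an
automorphism, $\pi(F')$ lies in a periodic subvariety $W\subsetneq X$. Take an irreducible
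component of $F'\times_W\widetilde W$ which dominates $F'$, and let $F''$ be a K\"ahler resolution
of it. The pullback of $\alpha$ to $F''$ is zero, because $F''\to X$ factors through
$\widetilde W$. The pullback by a surjective map of compact K\"ahler manifolds is injective on
cohomology. This proves the claim.

It follows that $a\cdot F=0$. So $\pi^*(\alpha\cdot A^m)=a\cdot H^m$ for all $m\geq 0$.

Suppose that $\alpha\cdot A^{d-k+1}=0$. Then $a$ is primitive for the K\"ahler class $H$. By the
Hodge--Riemann relations,
$$(\alpha\cdot\overline\alpha\cdot A^{d-k})=(a\cdot\overline a\cdot H^{d-k})\neq 0.$$
Expanding $A$ into generalized eigenvectors, we get (i), since $\la_d=1$.

Suppose that $\alpha\cdot A^{d-k+1}\neq 0$. Then $k\geq 2$, and some product
$\beta\nu_1\cdots\nu_{d-k+1}$ is an eigenvalue on $H^{2d-k+2}(X,\C)$. Its inverse is an eigenvalue
on $H^{k-2}(X,\C)$, which gives (ii).
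\end{proof}

\section{The optimal bound}

In this section we prove Theorem \ref{thmoptintro}. Normalization does not change the dynamical
degrees, so we work in setting (P). We fix an ample line bundle $L$. For a symmetric multilinear
form $Q$, we write $Q(A)$ for $Q(A,\dots,A)$.

The following lemma is what prevents the repetition of indices allowed in Theorem
\ref{thmdivintro}.

\begin{lem}\label{lemsqfree}
Let $Q$ be a symmetric $k$-linear form on $N$ which is positive on $k$-tuples of ample classes.
Assume that
\begin{itemize}
\item[(i)] $Q(f^*A_1,\dots,f^*A_k)=w\,Q(A_1,\dots,A_k)$ for a constant $w$;
\item[(ii)] there is $C>0$ such that $Q(A')/Q(A)\leq C\,(A'^d)/(A^d)$ for all ample $A\leq A'$.
\end{itemize}
Then $w=\prod_{i\in K}\mu_i$ for a subset $K\subseteq\{1,\dots,d\}$ with $k$ elements.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thmoptintro}]
Let $\theta\in N^1(X)\otimes\Q(\la_1)$ be an eigenvector for $\la_1$. As $\la_1^2>\la_2$, we have
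$\theta^2=0$ in $N^2(X)_\R$. Let $\beta=\sigma(\la_1)$ be a conjugate, and set
$\alpha:=\sigma(\theta)$. Then $f^*\alpha=\beta\alpha$, and
\begin{equation}\label{equiso}
(\alpha^2\cdot S)=0\quad\text{for every surface } S\subseteq X.
\end{equation}

Suppose first that $\beta$ is real. Then $\alpha$ is real. By (H) and \eqref{equiso}, the number
$Q(A_1,\dots,A_{d-1}):=(\alpha\cdot A_1\cdots A_{d-1})$ does not vanish when the $A_i$ are ample.
After changing the sign of $\alpha$, it is positive. Condition (i) of Lemma \ref{lemsqfree} holds
with $w=\la_d/\beta$.

Let $A\leq A'$ be ample. For $0\leq j\leq d-2$, set
$q(x,y):=(x\cdot y\cdot A'^j\cdot A^{d-2-j})$. This form is negative definite on the orthogonal
complement of $A$, and $q(\alpha,\alpha),q(A',A')\geq 0$. The Cauchy--Schwarz inequality on this
complement gives
$$\frac{q(\alpha,A')}{q(\alpha,A)}\leq 2\,\frac{q(A',A)}{q(A,A)}.$$
Multiplying over $j$, we get
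$$\frac{Q(A')}{Q(A)}\leq 2^{d-1}\frac{(A'^{d-1}\cdot A)}{(A^d)}\leq 2^{d-1}\frac{(A'^d)}{(A^d)}.$$
By Lemma \ref{lemsqfree}, and since $\la_d=\mu_1\cdots\mu_d$, we have $\beta=\mu_i$ for some $i$.

Suppose now that $\beta$ is not real. Write $\alpha=a+\sqrt{-1}\,b$, where $a,b\in N$ are linearly
independent. By \eqref{equiso}, on every surface $S$ the classes $a$ and $b$ are orthogonal and
have the same square. This square is $\leq 0$ by (H). So the class
$\xi:=-\alpha\cdot\overline\alpha$ is non-negative on all effective $2$-cycles.

Set $Q(A_1,\dots,A_{d-2}):=(\xi\cdot A_1\cdots A_{d-2})$. This number is positive when the $A_i$
are ample, because the form in (H) has no totally isotropic plane. Condition (i) holds with
$w=\la_d/|\beta|^2$.

For condition (ii), by continuity and scaling, we may assume that $A\leq A'$ are very ample. For
$0\leq j\leq d-3$, let $Y_j$ be a general complete intersection threefold of class
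$A'^j\cdot A^{d-3-j}$. By (S), the class
$$3\,\frac{(A'\cdot A^2\cdot Y_j)}{(A^3\cdot Y_j)}\,A-A'$$
is pseudo-effective on $Y_j$. So its product with $\xi\cdot Y_j$ is non-negative, that is,
$$\frac{(\xi\cdot A'\cdot Y_j)}{(\xi\cdot A\cdot Y_j)}\leq
3\,\frac{(A'\cdot A^2\cdot Y_j)}{(A^3\cdot Y_j)}.$$
Multiplying over $j$, we get
$$\frac{Q(A')}{Q(A)}\leq 3^{d-2}\frac{(A'^{d-2}\cdot A^2)}{(A^d)}\leq 3^{d-2}\frac{(A'^d)}{(A^d)}.$$
By Lemma \ref{lemsqfree}, we have $|\beta|^2=\mu_i\mu_j$ for some $i<j$.
\end{proof}

To prove Lemma \ref{lemsqfree}, we use Xie's computation of mixed degrees
\cite[Corollary 3.4]{Xie24}. We include the short proof for morphisms.

\begin{lem}\label{lemmixed}
For integers $n_1\geq\dots\geq n_d\geq 0$, we have
$(L_{n_1}\cdots L_{n_d})=e^{o(n_1)}\prod_{i=1}^d\mu_i^{n_i}$ as $n_1\to\infty$.
\end{lem}

\begin{proof}
Set $n_{d+1}:=0$. The product is obtained in $d$ steps, where the $k$-th step multiplies by $L$ and
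then applies $(f^{n_k-n_{k+1}})^*$ on $N^k(X)_\R$. This gives the upper bound
$e^{o(n_1)}\prod_k\la_k^{n_k-n_{k+1}}=e^{o(n_1)}\prod_k\mu_k^{n_k}$.

For the lower bound, set $G_k:=(L_{n_1}^k\cdot L_{n_{k+1}}\cdots L_{n_d})$. Apply (S) to compare
$L_{n_1}$ with $L_{n_k}$ on a general complete intersection whose class is a multiple of
$L_{n_1}^{k-1}$. For $2\leq k\leq d$ we get
$$G_k\leq d\,\frac{(L_{n_1}^k\cdot L_{n_k}^{d-k})}{(L_{n_1}^{k-1}\cdot L_{n_k}^{d-k+1})}\,G_{k-1}
=e^{o(n_1)}\mu_k^{n_1-n_k}G_{k-1}.$$
As $G_d=\la_d^{n_1}(L^d)$, this gives the lower bound for $G_1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemsqfree}]
For $\bn=(n_1,\dots,n_k)\in\Z^k$, set $h(\bn):=Q(L_{n_1},\dots,L_{n_k})>0$. By the Jordan normal form,
$$h(\bn)=\sum_{\nu\in\Sigma}p_\nu(\bn)\,\nu_1^{n_1}\cdots\nu_k^{n_k},$$
where $\Sigma$ is a non-empty set of $k$-tuples of eigenvalues of $f^*$, and the $p_\nu$ are non-zero
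polynomials. By (i), we have $\nu_1\cdots\nu_k=w>0$ for every $\nu\in\Sigma$.

Fix $\nu\in\Sigma$. Suitable difference operators kill the other terms of $h$ and reduce $p_\nu$ to a
non-zero constant. So the function $\nu_1^{n_1}\cdots\nu_k^{n_k}$ is a finite linear combination of
translates of $h$. Each translate of $h$ is bounded by a constant multiple of $h$, because $Q$ is
positive on ample classes and every $L_j$ is at most a multiple of $L$. Hence
\begin{equation}\label{equtrop}
\log h(\bn)=\max_{\nu\in\Sigma}\sum_{l=1}^kn_l\log|\nu_l|+O\big(\log(2+\|\bn\|)\big).
\end{equation}

Let $\tau_1<\dots<\tau_s$ be the logarithms of the absolute values of the eigenvalues of $f^*$ on
$N$. They include the $\log\mu_i$. Choose real numbers $a_1,\dots,a_s$ such that, for each $j<s$, the
graphs of $a_j+j\tau$ and $a_{j+1}+(j+1)\tau$ cross strictly between $\tau_j$ and $\tau_{j+1}$. Set
$$y(\tau):=\max_j(a_j+j\tau),\qquad A(t):=\sum_{j=1}^se^{ta_j}L_{tj}\quad(t\in\Z_{>0}).$$
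At $\tau=\tau_j$, the maximum defining $y$ is attained only by the index $j$. Expand $Q(A(t))$ and
$(A(t)^d)$ into their positive terms. By \eqref{equtrop} and Lemma \ref{lemmixed},
\begin{equation}\label{equrates}
\begin{aligned}
\lim_{t\to\infty}\frac1t\log Q(A(t))&=\max_{\nu\in\Sigma}\sum_{l=1}^ky(\log|\nu_l|),\\
\lim_{t\to\infty}\frac1t\log(A(t)^d)&=\sum_{i=1}^dy(\log\mu_i).
\end{aligned}
\end{equation}
For the second limit, we use that the maximizing index is a non-decreasing function of $\tau$.

Fix $\nu\in\Sigma$ attaining the maximum, and fix $j$. Increase $a_j$ by a small $\eta>0$. This replaces
$A(t)$ by a class $A'(t)\geq A(t)$. It increases $y(\tau_j)$ by $\eta$ and leaves $y(\tau_{j'})$ unchanged
for $j'\neq j$. So the first limit in \eqref{equrates} increases by at least
$\eta\,\#\{l\mid\log|\nu_l|=\tau_j\}$, and the second by exactly $\eta\,\#\{i\mid\log\mu_i=\tau_j\}$. By (ii),
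$$\#\{l\mid\log|\nu_l|=\tau_j\}\leq\#\{i\mid\log\mu_i=\tau_j\}.$$
As this holds for all $j$, the multiset $\{|\nu_1|,\dots,|\nu_k|\}$ is contained in the multiset
$\{\mu_1,\dots,\mu_d\}$. Since $w=|\nu_1\cdots\nu_k|$, the lemma follows.
\end{proof}

We end by showing that the bounds are attained.

\begin{exe}\label{exeopt}
Let $d\geq 2$ and $X=(\C/\Z[\sqrt{-1}])^d$. Let $f$ be given by the companion matrix of
$$P=T^d+\sum_{j=1}^{d-1}(u_j+\sqrt{-1}\,v_j)T^j+p_0,\qquad u_j,v_j\in\Z,\quad p_0\in\{1,2\}.$$
It is an automorphism when $p_0=1$. If $z_1,\dots,z_d$ are the roots of $P$ in order of decreasing absolute
value, then $\mu_j=|z_j|^2$.

When the $u_j,v_j$ are indeterminates, the non-constant coefficients of $P$ and $\overline P$ below the
leading one are algebraically independent. So the Galois group of $P\overline P$ over
$\Q(\sqrt{-1})(u,v)$ is $S_d\times S_d$. By Hilbert's irreducibility theorem, the Galois group over
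$\Q(\sqrt{-1})$ is still $S_d\times S_d$ for a Zariski dense set of integer points $(u,v)$. Outside a proper
algebraic subset, the $d(d+1)/2$ numbers $|z_jz_l|$, $j\leq l$, are distinct. Choose $(u,v)$ with both
properties.

Then $\la_1^2>\la_2$, and the conjugates of $\la_1=z_1\overline{z_1}$ include all the $z_j\overline{z_l}$. So
$c(\la_1)=d(d+1)/2$.

Suppose that $\prod_j|z_j|^{2k_j}=1$ with $k_j\in\Z$. Apply the Galois element which exchanges $z_j$ and $z_l$
and fixes all other roots of $P\overline P$. We get $(z_j/z_l)^{k_j-k_l}=1$, so $k_j=k_l$. Therefore the
absolute values of the conjugates of $\la_1$ generate a group of rank $d-1$ if $p_0=1$, and of rank $d$ if
$p_0=2$.
\end{exe}

\end{document}
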